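# Equivariant Fukaya categories at a singular level: proof of the Lekili–Segal conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to Y$ be an algebraic torus fibration with discriminant $D$, for example the conic bundle $zw=f(y)$. Lekili and Segal conjectured that the torus-equivariant wrapped Fukaya category of $X$, at the singular level of the moment map, is the wrapped Fukaya category of $Y\setminus D$. We prove this as an equivalence of $\mathbb Z$-graded $A_\infty$-categories, for tori of any rank and bases of any dimension.

## 1. Introduction

Teleman [Te] proposed that the equivariant Fukaya category of a Hamiltonian manifold computes the Fukaya category of its symplectic quotient. For a torus action on a Liouville manifold, the exact level of the moment map contains all the fixed points, so the quotient is usually singular. Lekili and Segal [LS, Conjecture A] predicted that nodal singularities should be deleted, and that Lagrangians should be wrapped around the deleted locus.

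The following was known.

* For free actions, Choa, Hu, Lau and Li [CHLL, §6] identify the equivariant wrapped category with that of the quotient. See also [LLL], [SC].
* For multiplicative hypertoric varieties, McBreen, Shende and Zhou [MSZ] prove an analogue of the conjecture through mirror symmetry, with an algebraic base change in place of equivariant Floer theory. Lee, Li, Liu and Mak [LLLM] compute the quotient side for hyperplane arrangements.
* The best general result at a singular level is [CHLL, §7]. For one invariant Lagrangian of a prescribed form near the fixed locus, it identifies the two self-Floer cohomologies as filtered vector spaces. It does not treat products or construct a functor.

### The theorem

Let $T$ be a compact torus of rank $m$. A *nodal $T$-fibration* is a $T_{\mathbb C}$-invariant holomorphic map $\pi:X\to Y$ of connected Stein manifolds with the following local form. Over a neighbourhood of each point of $Y$, and for some splitting $T\cong(S^1)^m$, it is equivariantly isomorphic to
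$$(\mathbb C^2)^k\times(\mathbb C^*)^{m-k}\times\mathbb C^{n-k}\to\mathbb C^n,\qquad (z,w,t,y')\mapsto(f,y'),\quad f_\alpha=z_\alpha w_\alpha, \tag{1.1}$$
over a neighbourhood of $0$. The first $k$ circles act on the copies of $\mathbb C^2$ with weights $(1,-1)$, and the others rotate $t$.

The fibration has *finite type* if $X$ has a $T$-invariant exhausting strictly plurisubharmonic function $\psi$ with compact critical set. This is automatic in the affine algebraic case. Examples are the varieties $\{z_\alpha w_\alpha=f_\alpha\}$ of [LS], where the $f_\alpha$ are sections of line bundles on a smooth affine variety cutting out a simple normal crossing divisor, and their quotients by freely acting subtori.

Let $D\subset Y$ be the discriminant, and put $Y^\circ=Y\setminus D$. Fix a smooth trivialization $\Omega$ of $K_Y^{\otimes2}$. It grades $Y^\circ$, and it grades $X$ because $K_X\cong\pi^*K_Y$. Coefficients lie in an algebraically closed field $\mathbb K$ of any characteristic.

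**Theorem 1.1.** *Let $\pi:X\to Y$ be a nodal $T$-fibration of finite type, graded as above. Then $Y\setminus D$ is a Stein manifold of finite type, and there is a cohomologically fully faithful $A_\infty$-functor*
$$\mathcal W_T(X)_{-\mathbf 1}\longrightarrow\mathcal W(Y\setminus D)$$
*whose image generates. It sends an invariant Lagrangian $L$ to a cylindrical completion of $\pi(L)\setminus D$. In particular, the pretriangulated envelopes of the two categories are quasi-equivalent.*

This is Conjecture A of [LS], with the grading prescribed there. The left side is the Borel-equivariant wrapped category of [CHLL]. The subscript specifies signs and is explained in §2. The right side does not depend on the choice of finite type Stein function, by [EG] and [HS].

Here are some consequences.

1. Conjecture B of [LS] concerns semifree circle actions with normal weights $(1,-1)$ along the fixed locus. It holds for holomorphic $\mathbb C^*$-actions on equivariantly graded Stein manifolds of finite type. Indeed, these are nodal fibrations by the holomorphic slice theorem [Sn].
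2. The category $\mathcal W_T(X)_{-\mathbf 1}$ is generated by finitely many invariant Lagrangians and is homologically smooth. Both properties pass to it from the wrapped category of the Weinstein manifold $Y^\circ$ [GPS2].
3. Let $X=\{zw=1+y_1+\dots+y_n\}\subset\mathbb C^2\times(\mathbb C^*)^n$, graded by the logarithmic volume form. Then $Y^\circ$ is the $n$-dimensional pair of pants. By [LP], the equivariant category is derived equivalent to $D^b\mathrm{Coh}\{x_0\cdots x_n=0\}$. This is the singular fibre predicted by Teleman's mirror picture.

We do not prove Conjecture B for non-holomorphic actions. Nor do we identify the image of the equivariant parameter, which is Conjecture D of [LS].

### The method

The real oriented blow-up $\widetilde Y$ of $Y$ along $D$ is a symplectic manifold with corners. We extend it across its faces to a Liouville manifold $M\cong Y^\circ$, reversing a symplectic cut. Invariant Lagrangians in $X$ then come from Lagrangians in $M$.

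We wrap by a Hamiltonian that rotates quickly around $D$, an idea suggested by [CHLL, §7]. This pushes every Floer generator outside $Y^\circ$ to high degree, both in $X$ and in $M$. In low degrees, both $A_\infty$-structures are then computed by polygons in $Y$.

* In $X$, a polygon meeting $D$ in $k$ points has $2^k$ orbits of lifts, with total sign $(1-1)^k$. This is the wall-crossing factor familiar from [Se] and [AAK]. Its cancellation for $\mathbb C^2$ was observed in [LS].
* In $M$, a degeneration argument shows that exactly the polygons avoiding $D$ survive.

Finally, an algebraic lemma recovers the wrapped categories from these low-degree parts.

## 2. The categories, and reduction to low degrees

We write $d^ch=dh\circ J$ and $\iota_{X_H}\omega=-dH$. After composing $\psi$ with a convex function, $\lambda_X=-d^c\psi$ has complete Liouville flow. The moment map $\mu$ is obtained by evaluating $\lambda_X$ on the generators of the action.

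### Branes

Distinct local branches of $D$ have distinct stabilizer circles, so the components $D_\alpha$ of $D$ are smooth. Each is the image of a set containing a critical orbit of $\psi$, so there are finitely many. Orient the stabilizer circles. Then $\pi^{-1}(D_\alpha)=D_\alpha^+\cup D_\alpha^-$, given locally by $z_\alpha=0$ and $w_\alpha=0$. Put
$$\mathcal E=\bigoplus_\alpha\mathcal O(D_\alpha^+).$$
This equivariant bundle is trivialized over $Y^\circ$ by its invariant tautological sections.

An *equivariant brane* is a graded, $T$-invariant, exact, cylindrical Lagrangian $L\subset X$ with an equivariant Pin structure on $TL\oplus\mathcal E$. Moduli spaces are oriented by the usual relative rule [FOOO, Ch. 8]: trivializing $\mathcal E$ over a disc gives a Pin structure on $TL$ along its boundary. These branes are the objects of $\mathcal W_T(X)_{-\mathbf 1}$.

When the $z_\alpha$ are functions, the condition says that the Pin structure of $L$ is bounding on the orbits of each coordinate circle. This is the meaning of $-\mathbf 1$ in [LS]. For nontrivial line bundles, $\mathcal E$ also contributes an ordinary background class. One may add any background class from $Y$ to both sides of Theorem 1.1, since it changes the signs of a polygon and of its lifts equally. In characteristic two, the setting of [CHLL], all of this can be ignored.

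### Wrapped categories

A *wrapping sequence* is a sequence of branes $L_1,L_2,\dots$ in general position, partitioned into infinite subsequences called *chains*. Consecutive members of a chain are joined by isotopies positive at infinity, and each chain is cofinal. For cofinality it suffices that the isotopy runs for infinite time with contact Hamiltonian bounded below by a positive constant.

The directed category $\mathcal O$ has $\mathcal O(i,j)=CF^*(L_i,L_j)$ for $i>j$, scalar endomorphisms, and no other morphisms. Each isotopy defines a degree zero *continuation class*, by counting one-punctured discs with moving boundary condition. Localizing at these classes gives the full subcategory of the wrapped category on the isotopy classes that occur.

In the equivariant case we use the Morse–Bott form of the Borel construction ([CHLL, §§5, 6.1], [HKLZ, §2.3]; compare [Sh, §4]). General position means that two branes meet cleanly in finitely many orbits $O$. Let
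$$E_N=(S^{2N+1})^m,\qquad E=\bigcup_NE_N,\qquad O_T=O\times_TE.$$
On $O_T$ choose Morse data with finitely many critical points of each index and a unique minimum $1_O$. Each $O\times_TE_N$ should be a union of descending manifolds. Then
$$CF_T^*(L,K)=\bigoplus_{O\subset L\cap K}CM^*(O_T)[-\deg O].$$
The operations count trees of pairs $(e,u)$ modulo $T$, joined at their corners by gradient lines in the $O_T$. Here $e\in E$, and $u$ is a polygon in $X$ for perturbation data depending equivariantly on $e$. A configuration whose output is at level $N$ lies entirely at level $N$.

We take two standard facts from the construction of these categories. See [GPS1, §3] and [AA, §3] for the ordinary case, and [CHLL, §§4–5] for the equivariant case.

**(F1)** On a finite collection of branes, the directed category and its continuation classes are independent of the auxiliary data, up to a quasi-isomorphism fixing the objects.

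**(F2)** For each chain, the functor $\varinjlim_iH^*\mathcal O(i,-)$, with $i$ running through that chain, sends continuation classes to isomorphisms.

For any directed category satisfying (F2), these colimits compute the morphism cohomology of the localization. That implication is purely algebraic [GPS1, §3].

### Truncation

Give a morphism $x\in\mathcal O(i,j)$ the *reduced degree*
$$|x|=\deg x-(i-j).$$
Let $\tau\mathcal O$ consist of the elements of negative reduced degree and the cocycles of reduced degree zero. Since $\mu^d$ has reduced degree $2-d$, this is an $A_\infty$-subcategory. It contains the continuation cocycles.

**Lemma 2.1.** *Let $\mathcal O,\mathcal O'$ be directed categories with the same objects and chains, both satisfying (F2). Assume that each morphism complex has cohomology bounded below and finite-dimensional in each degree. Suppose that, for every $N$, the full subcategories of $\tau\mathcal O$ and $\tau\mathcal O'$ on $1,\dots,N$ are related by a quasi-isomorphism that fixes objects and matches continuation classes. Then the localizations of $\mathcal O$ and $\mathcal O'$ are quasi-equivalent.*

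*Proof.* For fixed $j$, the truncation bound $i-j$ tends to infinity along each chain. Hence
$$\varinjlim_iH^*\tau\mathcal O(i,j)=\varinjlim_iH^*\mathcal O(i,j).$$
So $\tau\mathcal O$ satisfies (F2), and $\tau\mathcal O\to\mathcal O$ becomes a quasi-equivalence after localization. The same holds for $\mathcal O'$.

Replace $\tau\mathcal O$ and $\tau\mathcal O'$ by minimal models. Let $P_N$ be the nonempty set of strictly unital $A_\infty$-isomorphisms on the first $N$ objects that fix objects and match continuation classes. Morphism spaces are finite-dimensional, and directedness bounds the length of composable sequences. Therefore $P_N$ is a torsor for the $\mathbb K$-points of an affine algebraic group $G_N$.

For fixed $N$, the images of $G_{N'}\to G_N$ form a descending sequence of closed subgroups, so they stabilize. The images of $P_{N'}\to P_N$ are nested cosets of these subgroups, so they stabilize too. Thus $\varprojlim P_N$ is nonempty. Any of its elements is an isomorphism $\tau\mathcal O\to\tau\mathcal O'$ matching continuation classes. ∎

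## 3. Unfolding the singular quotient

### The reduced space has corners

By the Kempf–Ness convexity argument, each fibre of $\pi$ meets $\mu^{-1}(0)$ in one $T$-orbit, on which $\psi$ attains its fibrewise minimum $\psi_0$. On $Y^\circ$ the reduced Liouville form is $\lambda_0=-d^c\psi_0$.

Let $b:\widetilde Y\to Y$ be the real oriented blow-up along the $D_\alpha$. It has local coordinates $(|f_\alpha|,\theta_\alpha,y')$, where $\theta_\alpha=\arg f_\alpha$, and faces $H_\alpha=b^{-1}(D_\alpha)$. Write $D_I^\circ$ for the set of points lying on exactly those $D_\alpha$ with $\alpha\in I$. Thus $D_\emptyset^\circ=Y^\circ$. The fibres of $b$ over $D_I^\circ$ are tori $(S^1)^I$.

**Lemma 3.1.** *Both $\psi_0$ and $\lambda_0$ are smooth on $\widetilde Y$, and $d\lambda_0$ is symplectic up to the boundary. The characteristics of $H_\alpha$ are the $\theta_\alpha$-circles, and $\lambda_0|_{H_\alpha}$ is pulled back from their quotient.*

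*Proof.* In (1.1), Schwarz's theorem on smooth invariants writes $\psi$ as a smooth function of $|z_\alpha|^2,|w_\alpha|^2,f,|t|,y'$. Let $A_\alpha,B_\alpha$ be its derivatives in $|z_\alpha|^2,|w_\alpha|^2$. They are positive at $z=w=0$, by strict plurisubharmonicity. The first $k$ moment equations are $A_\alpha|z_\alpha|^2=B_\alpha|w_\alpha|^2$.

Substitute $|z_\alpha|^2=|f_\alpha|e^{q_\alpha}$ and $|w_\alpha|^2=|f_\alpha|e^{-q_\alpha}$. These equations become $e^{2q_\alpha}=B_\alpha/A_\alpha$. At $f=0$, the remaining moment equations do not involve $q$ and have positive definite Jacobian in $\log|t|$.

The implicit function theorem now expresses $q$ and $|t|$, and hence $\psi_0$, as smooth functions of $(|f_1|,\dots,|f_k|,f,y')$. At $f=0$, the derivative of $\psi_0$ in the variable $|f_\alpha|$ is $a_\alpha=2\sqrt{A_\alpha B_\alpha}>0$. Since $-d^c|f_\alpha|=|f_\alpha|d\theta_\alpha$, the form $\lambda_0$ is smooth on $\widetilde Y$. Along $f=0$,
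$$d\lambda_0=\omega_{D_I}+\sum_\alpha a_\alpha\,d|f_\alpha|\wedge d\theta_\alpha+\sum_\alpha d|f_\alpha|\wedge\gamma_\alpha, \tag{3.1}$$
where $\omega_{D_I}$ is a Kähler form in $y'$ and the $\gamma_\alpha$ have no $d\theta$ terms. This form is nondegenerate. The same formulas show that $\lambda_0|_{H_\alpha}$ involves neither $\theta_\alpha$ nor $d\theta_\alpha$. ∎

In particular, the Liouville field is tangent to all faces. Its derivative of $\psi_0$ is $|\nabla\psi|^2$, evaluated on the corresponding orbit.

Call an exact cylindrical Lagrangian $L\subset\widetilde Y$ *admissible* if it is transverse to all boundary strata and $b|_L$ is injective. Put
$$L^Y=b(L),\qquad L^X=\pi^{-1}(L^Y)\cap\mu^{-1}(0).$$

**Lemma 3.2.** *The assignment $L\mapsto L^X$ is a bijection from admissible graded Pin Lagrangians to equivariant branes, and it carries isotopies to isotopies. Each $L^Y$ is a submanifold with corners of a totally real $n$-dimensional submanifold of $Y$. The phase function of $L^X$ is pulled back from that of $L^Y$.*

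*Proof.* An invariant exact Lagrangian $K$ lies in $\mu^{-1}(0)$, as one sees by integrating $\lambda_X$ over circle orbits. At a point with $z=w=0$, the space $TK$ splits by weights. Its part in each $\mathbb C^2$ is an invariant Lagrangian plane, hence a graph $w_\alpha=c_\alpha\bar z_\alpha$ with $c_\alpha\ne0$.

So $K$ has local coordinates $(z,\arg t,p)$ in which
$$w_\alpha=c_\alpha(s,p)\bar z_\alpha,\qquad y'=y'(s,p),\qquad s_\alpha=|z_\alpha|^2,$$
where the functions are smooth and $p\mapsto y'(0,p)$ is Lagrangian in $D_I$. Its image in $Y$ is
$$f_\alpha=s_\alpha c_\alpha(s,p),\qquad y'=y'(s,p),\qquad s_\alpha\ge0. \tag{3.2}$$
This lifts to an admissible Lagrangian in $\widetilde Y$. Allowing slightly negative $s_\alpha$ gives the totally real extension.

Conversely, let $L$ be admissible. By transversality the $|f_\alpha|$, and hence the $s_\alpha=|f_\alpha|e^{q_\alpha}$, are part of a coordinate system on $L$. Taking symplectic complements shows that $TL$ meets the tangent spaces of the fibres of $b$ trivially. The same formulas therefore define a smooth immersed $L^X$. It is embedded because $b|_L$ is injective. Everything works with parameters.

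Over $Y^\circ$ we have $TL^X=\mathfrak t\oplus TL$, and $\mathcal E$ is equivariantly trivial. This matches phases and Pin structures on the free part. The rest of $L^X$ is a union of codimension two submanifolds. Around each of them, the polar framing of $TL^X$ and the tautological framing of $\mathcal E$ both turn once. Their total winding is even, so the Pin structure extends uniquely. ∎

### The manifold $M$

We may change $\psi$ on a compact set. By the equivariant Moser argument, this does not change $\mathcal W_T(X)_{-\mathbf 1}$.

**Proposition 3.3.** *After such a change, $\widetilde Y$ embeds as a closed codimension zero submanifold with corners in a Liouville manifold $(M,\lambda)$, with $\lambda|_{\widetilde Y}-\lambda_0$ the differential of a compactly supported function. Moreover:*

1. *There are open sets $U_\alpha\supset H_\alpha$, invariant under the Liouville flow, with commuting $\lambda$-preserving circle actions $R_\alpha$. On $H_\alpha$, the action $R_\alpha$ is free and its orbits are the characteristics. If $\xi_\alpha$ is its generator and $\rho_\alpha=\lambda(\xi_\alpha)$, then $M\setminus Y^\circ=\bigcup_\alpha\{\rho_\alpha\le0\}$.*
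2. *There are $\eta_0>0$ and a proper function $r>0$, homogeneous at infinity, such that $\{\rho_\alpha\le\eta_0r\}$ is closed in $M$ and $r$ is $R_\alpha$-invariant on it.*
3. *$\mathcal W(M)$ is generated by Lagrangians whose intersections with $\widetilde Y$ are admissible.*
4. *$M$ is Liouville isomorphic to a finite type Stein structure on $Y^\circ$, by a map homotopy inverse to the inclusion.*

*Proof.* **Step 1: standardize the critical points.** We arrange that $\psi_0$ is Morse on each $D_I^\circ$, and that near each critical point $p\in D_I^\circ$,
$$\psi_0=\psi_0(0,y')+\sum_{\alpha\in I}|f_\alpha|. \tag{3.3}$$
Start with the deepest strata. Adding a small function pulled back from $Y$ makes $\psi_0$ Morse on the stratum under consideration. Near a critical orbit $O$, put
$$\psi'=\psi(0,0,t,y')+\tfrac12\sum_\alpha(|z_\alpha|^2+|w_\alpha|^2).$$
This function is strictly plurisubharmonic and agrees with $\psi$ to first order along $z=w=0$.

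Let $\varrho$ be the distance from $O$. Choose an invariant logarithmic cutoff $\chi$ near $O$ with $\varrho|d\chi|$ and $\varrho^2|\nabla^2\chi|$ small. The Levi form of $\psi+\chi(\psi'-\psi)$ is a convex combination of positive forms plus a small error, so it is positive. This change gives (3.3) and does not affect the current or deeper strata. Near $p$, (3.3) has no critical points on shallower strata. So the critical points on the next strata form compact sets, and the induction continues.

**Step 2: make the form invariant near the faces.** Choose $c$ above all critical values, and work near $\widetilde Y_c=\{\psi_0\le c\}$. Choose compatible smooth tubular neighbourhoods of the $D_\alpha$ (see [FMZ]), standard in the coordinates (3.3). They give commuting collars of the $H_\alpha$ and commuting circle actions $R_\alpha$.

Treat one face at a time, with collar coordinate $s$ and generator $\xi$. Let $\lambda$ be the current form and $\bar\lambda$ its circle average. They have the same restriction to the face. Hence
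$$\bar\lambda-\lambda=dG+s\gamma,\qquad G=\int_0^s(\bar\lambda-\lambda)(\partial_s)\,ds,$$
for a smooth form $\gamma$. Choose a cutoff $\chi(s)$ of small support, equal to one near zero, with $s\chi'$ small. Set
$$\lambda'=\lambda+d(\chi G)+\chi s\gamma.$$
Then
$$d\lambda'=(1-\chi)d\lambda+\chi\,d\bar\lambda+s\chi'\,ds\wedge\gamma.$$
The forms $d\lambda$ and $d\bar\lambda$ have the same restriction to the face, with kernel spanned by $\xi$. Both pair $\partial_s$ positively with $\xi$. Thus $d\lambda'$ is symplectic.

We have $\lambda'-\lambda=O(1)\,ds+O(s)$ and $d\lambda'-d\lambda=ds\wedge O(1)+O(s)$. So the Liouville fields satisfy $Z'-Z=O(1)\,\xi+O(s)$. Since $\xi\psi_0=O(s)$, we get $Z'\psi_0=Z\psi_0+O(s)$. Nothing changes near the critical points, by (3.3). For a sufficiently thin cutoff, $\psi_0$ therefore remains a Lyapunov function.

The construction commutes with the other circle actions. It thus preserves the invariance already obtained, and the property that the restriction to each face is a pullback. The zeros of the resulting field $Z$ are the tori $b^{-1}(p)$. Near such a torus the form is $\lambda_{D_I}+\sum|f_\alpha|d\theta_\alpha$.

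**Step 3: make the flow Morse–Smale.** The flow preserves strata and descends to each $D_I^\circ$. For $q\in D_J^\circ$, the stable manifold $W^s(q)$ of $b^{-1}(q)$ is the preimage of the stable manifold of $q$ in $D_J^\circ$. It is isotropic. The unstable manifolds $W^u(p)$ are transverse to the strata, since this holds in the local model.

In increasing order of critical values, apply the usual general position perturbation [CE, Ch. 12] inside $D_J^\circ$. It adds a small exact form supported in a shell around $q$. Extend its primitive invariantly, using the local model. This makes $W^u(p)$ and $W^s(q)$ transverse for all $p,q$.

**Step 4: extend across the faces.** Extend the collars slightly to negative values. Extend $\lambda$ invariantly, using the same product formula near the zeros. The function $\rho_\alpha=\lambda(\xi_\alpha)$ vanishes transversely on $H_\alpha$, and invariance gives $Z\rho_\alpha=\rho_\alpha$. For small $\delta$,
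$$\{\psi_0\le c,\ \rho_\alpha\ge-\delta\text{ for all }\alpha\}$$
is therefore a Liouville domain with corners. Let $M$ be its completion.

Steps 2 and 3 give a homotopy $\lambda_t$ of Liouville forms on $\widetilde Y_c$. Complete along the outer boundary and apply Moser's argument. The Moser field is tangent to the faces, because $\dot\lambda_t$ vanishes on their characteristics. This identifies the original $(\widetilde Y,\lambda_0)$ with the region $\rho_\alpha\ge0$ in $M$, up to a compactly supported exact form.

Conjugating by the Liouville flow extends $R_\alpha$ to the set $U_\alpha$ of points whose backward trajectories approach $H_\alpha$. This proves (1). For (2), take any radial function and average it successively under the $R_\alpha$, using homogeneous invariant cutoffs.

**Step 5: generators.** Since $Z\rho_\alpha=\rho_\alpha$, the core of $M$ lies in $\widetilde Y$. It is the union of the $W^s(p)$.

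Suppose $W^s(p)$ is Lagrangian, with $p\in D_I^\circ$. Each $x\in b^{-1}(p)$ has a Lagrangian unstable manifold $C_x$. Near $x$ it is the product of a cocore in $D_I$ and a fibre of $T^*(S^1)^I$. It is transverse to the strata and meets each fibre of $b$ at most once. Indeed, both properties hold near $x$, and the flow preserves the strata and the fibres.

Call $x$ *good* if $C_x$ meets the core only at $x$. Then $C_x$ is properly embedded and conical. Goodness is an open condition, and near a good point the core coincides with $W^s(p)$.

We have $\dim W^u(p)=n+|I|$ and $\dim W^s(q)\le n$. By Step 3, the spaces of connecting trajectories have dimension less than $|I|$. So the bad points of $b^{-1}(p)$ are covered by manifolds of dimension less than $|I|$.

The core is thus the union of an open Lagrangian part, formed by the stable manifolds of good points, and a closed part covered by manifolds of dimension less than $n$. Each component of the Lagrangian part is met by some $C_x$ that meets the whole core exactly once, transversely. These are the hypotheses of generation by generalized cocores [GPS2, Theorem 1.14]. This proves (3).

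**Step 6: the Stein structure.** Choose a metric on $\mathcal O(D)$ for which $\sigma=-\log\|s_D\|$ is plurisubharmonic on $Y^\circ$, where $s_D$ is the tautological section. The form $\beta=-d^c\sigma$ is smooth on $\widetilde Y$, and $\beta(\partial_{\theta_\alpha})=-1$ on $H_\alpha$. For small $\epsilon>0$, the Liouville field of $\lambda_t+\epsilon\beta$ therefore points outward along every face of $\widetilde Y_c$.

Put $\psi^\circ=\kappa(\psi_0)+\epsilon\sigma$, where $\kappa$ is convex and equals the identity up to $c$. The form $\lambda_0$ has no zeros on $\{\psi_0\ge c\}$. If $\epsilon$ is small and $\kappa'$ grows fast enough, $\psi^\circ$ is exhausting and has no critical points in that region. It has none near the faces either. So it is a finite type Stein function, whose completion is that of $(\widetilde Y_c,\lambda_0+\epsilon\beta)$.

Deform this form to $\lambda+\epsilon\beta$. Then extend $\beta$ across the faces and use the family of Liouville domains
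$$\bigl(\{\psi_0\le c,\ \rho_\alpha\ge-u\delta\},\ \lambda+(1-u)\epsilon\beta\bigr),\qquad 0\le u\le1.$$
This proves (4). ∎

Call a brane $L\subset M$ *admissible* if $L\cap\widetilde Y$ is admissible. Define $L^Y$ and $L^X$ from that intersection.

**Lemma 3.4.** *Every equivariant brane is equivariantly isotopic to $L^X$ for some admissible brane $L\subset M$.*

*Proof.* Start with an admissible $K\subset\widetilde Y$, with primitive $g$. The time-one flow of a function $\kappa(r)$ changes the primitive on an end by $r\kappa'-\kappa$. Use a slowly varying, eventually constant $\kappa$ on each end to make $g$ compactly supported.

Choose $c$ with $g=0$ near $\{r\ge c\}$. Near each stratum, $K$ embeds in the quotient by the corresponding circle actions. So $g$ extends to a function $\tilde g$ on $M$ that is $R_\alpha$-invariant near $H_\alpha$ and vanishes near $\{r\ge c\}$.

Extend $K$ across the faces to a submanifold $K'$. The form $(\lambda-d\tilde g)|_{K'}$ vanishes on $K$. By transversality, it extends to a form $\zeta$ vanishing on $\widetilde Y$, hence vanishing to infinite order along its boundary. On $\{r\le c,\ \rho_\alpha\ge-\delta\}$, consider
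$$\lambda_u=\lambda-u(d\tilde g+\zeta),\qquad 0\le u\le1.$$
For small $\delta$ these are Liouville forms. Along the respective faces, $Z_u\rho_\alpha=-\delta+O(\delta^2)$ and $Z_ur=c+O(\delta^2)$. So this is a homotopy of Liouville domains.

Since $\lambda_1|_{K'}=0$, the submanifold $K'$ completes to a conical Lagrangian. Transport it back to $M$ by Moser's argument. On $\widetilde Y$ the Moser isotopy is the Hamiltonian flow of $\pm\tilde g$, which preserves admissibility. The grading and Pin structure extend because the completed Lagrangian retracts onto $K$. ∎

## 4. A wrapping that separates degrees

Recall that a grading assigns to a Lagrangian plane $\Lambda$ a real phase $\vartheta(\Lambda)$, with $\Omega(\Lambda)\in e^{2\pi i\vartheta}\mathbb R_{>0}$. The degree of an intersection from $L$ to $K$ differs from $\vartheta(TK)-\vartheta(TL)$ by an amount bounded in terms of the dimension. This also holds for clean intersections.

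We will use the following general position conditions.

* In $M$, the branes are pairwise transverse and disjoint at infinity. They have no triple points and no intersections on $\partial\widetilde Y$. No point lies on every member of a continuation isotopy.
* In $Y$, their images are disjoint at infinity. At a common point of $D_I^\circ$, their intersections with $D_I$ are transverse. The differences of their angles $\theta_\alpha$ are nonzero modulo $\pi$, and are distinct from one another and from the Kähler angles in $D_I$.

These conditions are achieved stratum by stratum, starting with the deepest. Use small Hamiltonians that are $R_\alpha$-invariant near $H_\alpha$. Locally they include $h_0(y')+\sum\rho_\alpha h_\alpha(y')$, so they move the Lagrangian in $D_I$ and its normal angles independently.

The tangent spaces of $L_i^Y$ and $L_j^Y$ at a common point then form a direct sum of pairs of distinct real lines in $\mathbb C$. Thus the usual degree and Fredholm theory apply, including at points of $D$. Also, $L_i^X\cap L_j^X$ is a finite clean union of orbits. The free orbits correspond to the intersection points in $Y^\circ$ and have the same degrees.

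**Proposition 4.1.** *Given countably many admissible branes in $M$, there is a wrapping sequence $(L_i)$ of admissible branes containing their admissible isotopy classes, such that $(L_i^X)$ is a wrapping sequence in $X$. For $i>j$, all of the following have reduced degree at least $2$:*

* *the points of $L_i\cap L_j$ outside $Y^\circ$;*
* *the points of $L_i^Y\cap L_j^Y$ on $D$;*
* *the non-free orbits in $L_i^X\cap L_j^X$.*

*Proof.* Let $\vartheta^M$ be the phase for a cylindrical compatible almost complex structure and a volume form representing the grading of $M$. Let $\vartheta^Y$ be the phase for $\Omega$ on $Y^\circ$.

We first show that $\vartheta^M-\vartheta^Y$ is bounded over $Y^\circ\cap\{r\le c\}$, uniformly in the plane. For either structure, the phase difference between two planes is within a fixed distance of their Maslov index. So it suffices to check one local field of planes near each boundary point.

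Choose a smooth Lagrangian field $\Lambda$ containing the relevant $\xi_\alpha$. It is tangent to the faces, so $d\log f_1\wedge\dots\wedge d\log f_k\wedge dy'$ is smooth on a frame of $\Lambda$. This value is nonzero at the corner. Indeed, $\xi_\alpha$ is a positive multiple of $\partial_{\theta_\alpha}$ on $H_\alpha$, and $\Lambda$ projects to a Lagrangian plane in $D_I$. Hence $\vartheta^Y(\Lambda)$ is continuous up to the boundary, which proves the bound. The same computation shows that a full turn of $R_\alpha$ raises the phase by $2$.

For $0<\eta<\eta_0$, choose a convex function $h$ with $h'=-1$ on $(-\infty,0]$ and $h=0$ on $[\eta,\infty)$. Define
$$H=r\Bigl(\eta+\sum_\alpha h(\rho_\alpha/r)\Bigr).$$
It is homogeneous at infinity and satisfies $H\ge\eta r$. Its flow $\phi^t$ preserves $r$, the faces and admissibility. The resulting isotopies are positive and cofinal in $M$. They are also positive and cofinal in $X$, where their generating functions along the Lagrangians are the pullbacks of $H$.

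We have
$$X_H=\sum_\alpha h'(\rho_\alpha/r)\,\xi_\alpha+aX_r,\qquad 0<a\le C\eta,$$
and the coefficients are constant along trajectories. Freeze them at a point. The derivative of $\phi^t$ differs from that of the frozen flow by a shear along the isotropic span of $X_r$ and the relevant $\xi_\alpha$. Such a shear preserves a Lagrangian plane, so it changes phases by a bounded amount. The flow of $r$ changes phases at a bounded rate. Consequently
$$\vartheta^M(\phi^t_*\Lambda)\le\vartheta^M(\Lambda)+\frac t\pi\sum_\alpha h'(\rho_\alpha/r)+C'\eta t+C''.$$
Outside $Y^\circ$, one of the derivatives $h'$ is $-1$ and none is positive. Fix $\eta$ with $C'\eta<1/\pi$. Then phases tend uniformly to $-\infty$ on $M\setminus Y^\circ$.

Partition the positive integers into chains, one for each given brane. Construct $L_i$ inductively by applying $\phi^t$, for large $t$, to its predecessor or to the given initial brane. Then perturb slightly to general position.

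Since $\phi^t$ preserves $r$, the intersections with $L_1,\dots,L_{i-1}$ lie in a compact set independent of $t$, both in $M$ and in $Y$. The phases of these earlier branes are bounded. The phase of $L_i$ outside $Y^\circ$ is as negative as we please. By the comparison above and Lemma 3.2, so are the phases of $L_i^Y$ on $D$ and of $L_i^X$ on non-free orbits. Taking $t$ large gives all the required inequalities. ∎

## 5. Polygons in the base

Fix this sequence, and from now on consider only $L_1,\dots,L_N$. A *polygon* has one output $x_0$ and $d\ge1$ inputs, with boundary conditions in the directed order. Strips are assumed nonconstant and are taken modulo translation. We also allow $d=0$, meaning a continuation disc. The virtual dimension in $Y$ or $M$ is
$$|x_0|-\sum_{k=1}^d|x_k|+d-2\quad(d\ge1),\qquad\qquad \deg x_0\quad(d=0). \tag{5.1}$$

Call $(x_0;x_1,\dots,x_d)$ a *low problem* if all inputs have reduced degree at most zero and (5.1) is at most zero. Then $|x_0|\le1$. By Proposition 4.1, all the corners lie in $Y^\circ$.

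Choose $c$ so large that, on $\{\psi_0\ge c-1\}$, the branes and isotopies are cylindrical, the branes are disjoint, and $\lambda=\lambda_0$. Let $U\Subset Y^\circ$ be a union of small balls around the intersection points in $Y^\circ$.

We use small domain-dependent perturbations $J$ of the complex structure of $Y$. They are supported in $U$ and away from the boundary of the domain. On strips they depend only on the transverse coordinate. On other domains they are consistent under gluing and converge rapidly to the strip data on the ends, as in [AS]. Polygons in $Y$ have boundary on the $L_i^Y$. Their linearizations are taken using the totally real extensions of Lemma 3.2.

**Lemma 5.1.** *For generic small $J$, every polygon in $Y$ with output in $Y^\circ$ is regular. Every rigid polygon with all corners in $Y^\circ$ meets $D$ only at interior points of its domain, transversely, and in the smooth locus of $D$.*

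*Proof.* Such a polygon is nonconstant and maps a neighbourhood of its output into $U$. The usual transversality argument applies there ([FHS] for strips, [AS] for other domains). An element of the cokernel of the universal linearization vanishes on an open set, and hence everywhere.

Apply the same argument to sections with prescribed vanishing at a marked point. It shows that evaluation of the one-jet at a point mapping near $D$ is a submersion. An interior tangency to $D$, or an intersection with its singular locus, has real codimension two. If a boundary point maps to $D_\alpha$, then the nonnegative coordinate $s_\alpha$ in (3.2) has a double zero along the boundary. This has codimension one. None of these occurs for a generic rigid polygon. ∎

Limits of polygons will be examined only as far as their first corners on $D$. A *pruned tree* for a low problem is a tree of $J$-polygons, rooted at $x_0$, whose components all have outputs in $Y^\circ$. Each leaf is either an original input or a point of $D$ that replaces a nonempty consecutive block of original inputs. For $d=0$, it is a chain of strips ending in a continuation disc or at a point of $D$.

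**Lemma 5.2.** *A pruned tree for a low problem is a single rigid polygon with the original corners. In particular, (5.1) is zero.*

*Proof.* Suppose $d\ge1$. All components are regular, so the sum of their virtual dimensions is nonnegative. Compare this sum with (5.1). Each internal node lowers it by one. Replacing a block of $l$ inputs by a point $y\in D$ lowers it by
$$|y|-\sum_{\text{block}}|x_k|+(l-1)\ge2.$$
Since (5.1) is at most zero, neither can occur.

For $d=0$, degrees strictly increase along the strips towards the output. A chain starting on $D$ would therefore give $|x_0|\ge2$, which is impossible. In the other case the dimension count excludes strips. ∎

Let $n(x_0;x_1,\dots,x_d)$ be the signed number of rigid $J$-polygons for a low problem that avoid $D$. We will see that this is a finite count, and that it gives the structure constants in both $X$ and $M$.

## 6. The equivariant structure constants

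Choose a holomorphic trivialization $\pi^{-1}(U)=U\times T_{\mathbb C}$. The product with $J$ defines a $T_{\mathbb C}$-invariant almost complex structure $\tilde J$ on $X$, for which $\pi$ is holomorphic. A *lift* of a polygon $u$ is a $\tilde J$-polygon over $u$ with boundary on the $L_i^X$.

**Lemma 6.1.** *Let $u$ be a rigid polygon with corners in $Y^\circ$ that meets $D$ in $k$ points. Its lifts form $2^k$ free $T$-orbits, all regular. Their signed count is $\operatorname{sign}(u)$ if $k=0$, and zero otherwise.*

*Proof.* A lift cannot pass through $z_\alpha=w_\alpha=0$, since $f_\alpha\circ u$ has simple zeros. At each of the $k$ points it therefore chooses one of the branches $D_\alpha^\pm$.

Fix these choices, and delete the other branch from each singular fibre of $u^*X$. What remains is a holomorphic principal $T_{\mathbb C}$-bundle over the domain $S$. The boundary condition is one $T$-orbit in each boundary fibre.

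Choose a smooth section satisfying this condition and converging exponentially at the corners. Every other section differs from it by $\exp\zeta$, with $\zeta:S\to\mathfrak t_{\mathbb C}$. The equation for a lift is
$$\bar\partial\zeta=\gamma,\qquad \zeta(\partial S)\subset\mathfrak t,$$
for a given exponentially decaying form $\gamma$. This Riemann–Hilbert problem on the disc has a solution, unique up to a constant in $\mathfrak t$. So each choice of branches gives exactly one orbit of lifts.

For a lift $\tilde u$, there is an exact sequence of Cauchy–Riemann problems
$$0\to(\mathfrak t_{\mathbb C},\mathfrak t)\to(\tilde u^*TX,TL^X)\to(u^*TY,TL^Y)\to0.$$
The first operator is surjective, with kernel $\mathfrak t$. Hence $\tilde u$ is regular. If we used the Pin structures pulled back from $Y^\circ$, this sequence would give its orbit the sign of $u$.

Those Pin structures correspond to the tautological trivialization of $\mathcal E$ along the boundary. The orientation rule instead uses a trivialization that extends over the disc. The two differ by a loop whose winding number is $\tilde u\cdot\sum D_\alpha^+$. Changing the Pin structure along the boundary reverses the orientation. Therefore
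$$\operatorname{sign}(\tilde u)=(-1)^{\tilde u\cdot\sum D_\alpha^+}\operatorname{sign}(u).$$
Summing over the choices gives $(1-1)^k\operatorname{sign}(u)$. ∎

The perturbation $\tilde J$ is not compactly supported. The next lemma allows us to cut it off.

**Lemma 6.2.** *The polygons of Lemma 6.1 lie in $\{\psi_0\le c-1\}$. Their lifts lie in a compact subset of $X$ that is independent of the sufficiently small perturbation $J$.*

*Proof.* Where $\psi_0>c-1$, the function $\psi_0\circ u$ is subharmonic, including at the isolated points mapping to $D$. Its outward normal derivative is zero for fixed cylindrical boundary conditions and nonpositive for continuation conditions. The maximum principle gives the first assertion.

By (1.1), the holomorphic functions of a given $T$-weight form a line bundle on $Y$. Cartan's Theorem A gives finitely many global weight functions $F_a$ such that $(\pi,F_1,F_2,\dots)$ is proper over $\{\psi_0\le c\}$. Choose them nonzero over the intersection points in $Y^\circ$, and take $U$ so small that they are nonzero over $\overline U$. These choices precede the choice of $J$.

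Over $U$, each $\log|F_a|$ is the sum of a linear function of $\log|t|$ and a pluriharmonic function on $U$. The former remains harmonic along lifts. Let $\varphi$ be smooth and strictly plurisubharmonic on $Y$. Then
$$\Delta\log|F_a\circ\tilde u|\ge-\epsilon(1+|du|^2),\qquad \Delta(\varphi\circ u)\ge c_0|du|^2-\epsilon,$$
where $c_0>0$ is fixed and $\epsilon$ tends to zero with the perturbation. So the sum of the two functions has Laplacian at least $-1$.

Its boundary values are uniformly bounded above. The thin parts of our domains are strips of width one, so the bounded solutions of $\Delta q=-1$, $q|_{\partial S}=0$ are uniformly bounded. The maximum principle now bounds every $|F_a\circ\tilde u|$. ∎

Choose $c_1>c$ so that these lifts lie in $\{\psi<c_1\}$. Cut off the perturbation on $\{c_1\le\psi\le c_1+1\}$. For small $J$, the result is tame, and is integrable and convex at infinity.

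For the unperturbed structure, every polygon in $X$ lies in $\{\psi\le c\}$. By Gromov compactness, every polygon for a sufficiently small cut-off perturbation lies in $\{\psi<c_1\}$. So every such polygon projects to a $J$-polygon, and none of the lifts in Lemma 6.1 is lost.

A Gromov limit in $X$, projected to $Y$ and stopped at its first corners on $D$, is a pruned tree. Its strips project nontrivially because their two ends have different actions. Lemma 5.2 therefore implies that each low problem has finitely many rigid polygons in $Y$. Otherwise their lifts would converge, and the polygons would accumulate at a regular rigid polygon.

For an intersection point $x\in Y^\circ$, write $1_x$ for the minimum on the Borel construction of the orbit over $x$.

**Proposition 6.3.** *Use sufficiently small generic Borel perturbations of the cut-off $\tilde J$. If $|x_1|,\dots,|x_d|\le0$, then*
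$$\mu^d(1_{x_1},\dots,1_{x_d})=\sum_{x_0}n(x_0;x_1,\dots,x_d)\,1_{x_0}.$$
*The same formula with $d=0$ gives the continuation cocycles.*

*Proof.* The output has reduced degree at most one. So each of its terms lies over a free orbit, say over $x_0$, and is a critical point of some index $p\ge0$. The virtual dimension (5.1) is then $-p$. Only finitely many outputs are possible, and they lie in a fixed finite Borel approximation.

Suppose contributing configurations exist for a sequence of perturbations tending to zero. Their Gromov limit gives a pruned tree in $Y$, since gradient lines within an orbit project to points. By Lemma 5.2, $p=0$ and the limit has a single component, which lifts a rigid polygon.

By Lemma 6.1, the space $\mathcal M$ of these lifts is a finite union of regular free orbits. Each component of $\mathcal M\times_TE$ evaluates diffeomorphically onto the Borel construction at every corner. The output constraint selects one point of that component. The input constraints are the open dense ascending manifolds of the minima, so generically they hold at that point.

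Each orbit of lifts thus gives one regular configuration, which persists uniquely under small perturbations. Lemma 6.1 gives their signed count. ∎

## 7. The structure constants in $M$

We now let $J$ fill out $Y^\circ\subset M$. Choose a Liouville domain $M_c\subset M$ with $M_c\cap\widetilde Y=\{\psi_0\le c\}$. We take $c$ large enough from the outset that the branes and isotopies are cylindrical near and outside its boundary.

Also fix, before choosing $J$, a holomorphic map $g:Y\to\mathbb C^q$ that, near $\{\psi_0\le c+1\}$, vanishes exactly on $D$ and embeds the complement of $D$. To obtain it, take functions with common zero set $D$, together with their products with the coordinates of a Stein embedding. Put
$$K_\nu=\{\psi_0\le c+1,\ |g|\ge1/\nu\}\subset Y^\circ.$$

### Almost complex structures

The rigid polygons for low problems meet $D$ at finitely many smooth points. At each of them choose centred holomorphic coordinates $(f,y')$. Extend $(s,\theta,y')=(|f|,\arg f,y')$ to coordinates on a neighbourhood
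$$V=\{|s|<\epsilon,\ |y'|<\epsilon\}\subset M$$
of the circle above that point. Choose these neighbourhoods pairwise disjoint, inside $M_c$, and away from $U$ and all intersection points.

Let $\delta_\nu\to0$. Choose a smooth $\ell=\ell_\nu(s)$ equal to $|s|$ for $|s|\ge\delta_\nu$, and between $\delta_\nu/2$ and $\delta_\nu$ elsewhere. Define $\kappa>0$ by $\kappa'/\kappa=1/\ell$ and $\kappa(s)=s$ for $s\ge\delta_\nu$. Then $\kappa(s)=c_\nu/|s|$ for $s\le-\delta_\nu$, for some $c_\nu>0$. Let $J_\nu$ on $V$ be the complex structure that makes
$$F_\nu=(y',\ \kappa e^{i\theta},\ c_\nu\kappa^{-1}e^{-i\theta}):V\to\mathbb C^{n+1}$$
holomorphic. It agrees with $J$ for $s\ge\delta_\nu$.

**Lemma 7.1.** *For small $\epsilon$ and large $\nu$, the structure $J_\nu$ is tame. There is $\hbar>0$, independent of $\nu$, with the following property. Consider a disc in $M$ that is holomorphic for a tame extension of $J_\nu$, and whose boundary is a noncontractible loop in $V$ contained in $\{|F_\nu|<\epsilon/4\}$. Its area is at least $\hbar$.*

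*Proof.* Use the metric
$$G_\nu=|dy'|^2+\ell^{-1}ds^2+\ell\,d\theta^2.$$
By (3.1),
$$\omega=\omega_D+a\,ds\wedge d\theta+ds\wedge\gamma+O(s),$$
where $a>0$ and $\gamma$ has no $d\theta$ term. The first two terms tame $J_\nu$ uniformly with respect to $G_\nu$. Since $|s|\le2\ell$, the remaining terms have $G_\nu$-norm $O(\ell^{1/2})$. Hence $\omega(v,J_\nu v)\ge c_0G_\nu(v,v)$ when $\epsilon$ is small.

Both $\kappa$ and $c_\nu/\kappa$ are at most $2\ell$. So $F_\nu$ is uniformly Lipschitz for $G_\nu$. Also $|F_\nu|\ge\epsilon$ on $\partial V$.

The disc must leave $V$, so it contains a point where $|F_\nu|=\epsilon/2$. Apply Lelong's area inequality to its image under $F_\nu$, in the ball of radius $\epsilon/4$ around the image of that point. This gives the lower bound. ∎

Take $\delta_\nu$ small enough that the local structures agree with $J$ on $V\cap K_\nu$. Extend them to tame Floer data $J_\nu$ on $M$ that equal $J$ on $K_\nu$ and are of contact type along $\partial M_c$ and at infinity. These requirements are compatible because $\lambda\circ J=d\psi_0$ along $\partial M_c\cap Y^\circ$.

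Make the data regular by perturbations near the intersection points that tend to zero as $\nu\to\infty$. By the integrated maximum principle [AS, Lemma 7.2], all polygons lie in $M_c$. Exactness bounds their areas uniformly.

### Compactness without control outside $Y^\circ$

We use the following boundary regularity theorem [Ch], [CCS]. If the cluster set of a bounded holomorphic disc along a boundary arc lies in a compact subset of a smooth totally real submanifold, then the disc extends smoothly to that arc.

**Lemma 7.2.** *Let $u_\nu$ be $J_\nu$-holomorphic maps to $M_c$ of bounded area, with our boundary conditions, defined on subsets exhausting a domain $S$. Suppose that on some nonempty open set they take values in a fixed compact subset of $Y^\circ$. Then there is a finite energy $J$-holomorphic map $v:S\to Y$, with boundary on the $L_i^Y$, such that a subsequence converges to $v$ in $C^\infty_{\mathrm{loc}}$ on $v^{-1}(Y^\circ)$.*

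*Proof.* Choose $\chi$ equal to zero on $[0,1]$ and to one on $[2,\infty)$. Set
$$w_\nu=\chi(\nu|g(u_\nu)|)\,g(u_\nu),$$
extended by zero where $u_\nu\notin Y^\circ$. The maps $x\mapsto\chi(\nu|x|)x$ are uniformly Lipschitz. Over compact subsets of $Y$, the reduced metric dominates a multiple of any smooth metric on $Y$, because $\pi$ is locally Lipschitz. Thus the $w_\nu$ are bounded and have bounded Dirichlet energy.

Pass to a subsequence converging to $w$ weakly in $W^{1,2}_{\mathrm{loc}}$ and almost everywhere, with boundary traces also converging almost everywhere.

*The equation.* Where $|w_\nu|>2/\nu$, the map $w_\nu$ solves a Cauchy–Riemann equation. Away from the origin, these equations converge to
$$\bar\partial w+A(z,w)\overline{\partial w}=0. \tag{7.1}$$
Here $A$ is smooth and small. It vanishes for $w$ near zero and for $z$ near $\partial S$.

Multiply the equations by a cutoff function of $w_\nu$ supported away from zero, and pass to the weak limit. This proves (7.1) almost everywhere on $\{w\ne0\}$. It also holds on $\{w=0\}$, because a Sobolev map has zero derivative almost everywhere on a level set. Since $A$ is small, the Calderón–Zygmund estimate gives $w\in W^{1,p}_{\mathrm{loc}}$ in the interior for some $p>2$. So $w$ is smooth there.

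By hypothesis $w\not\equiv0$. It is holomorphic near each interior zero, so these zeros are isolated. The bounded map $v=g^{-1}\circ w$ extends holomorphically across them. It has finite energy by lower semicontinuity.

*The boundary.* Near $\partial S$, the map $w$ is bounded and holomorphic. By the F. and M. Riesz uniqueness theorem, its trace is nonzero almost everywhere. So the trace of $v$ lies in the appropriate $L_i^Y$ almost everywhere.

Embed $Y$ in a Euclidean space and use half-plane coordinates. For $z$ at distance $\varrho$ from the boundary, the mean value and Poincaré trace inequalities give
$$\frac1\varrho\int_{|x-\operatorname{Re}z|<\varrho}|v(z)-v(x)|^2\,dx\le C\int_{B_{3\varrho}(\operatorname{Re}z)\cap S}|dv|^2.$$
The right side tends to zero with $\varrho$. Hence the cluster set lies in $L_i^Y$, and $v$ is smooth up to the boundary. For a moving boundary condition, apply the regularity theorem to the graph of $v$.

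*Convergence.* Suppose $v(z)\in Y^\circ$. By the Courant–Lebesgue estimate, for at least half of the radii in $[\varrho^2,\varrho]$, measured logarithmically, the circle or semicircle about $z$ has $w_\nu$-length $O(|\log\varrho|^{-1/2})$. By $L^2$ convergence, for large $\nu$ one of these curves passes close to $w(z)$.

Thus $u_\nu$ maps that curve to a short loop or arc near $v(z)$. By exactness, the enclosed area is small. Monotonicity in a fixed neighbourhood of $v(z)$, applied to graphs for domain-dependent data, keeps the enclosed disc near $v(z)$. Elliptic estimates give smooth convergence near $z$. ∎

**Proposition 7.3.** *For large $\nu$, the signed count of $J_\nu$-polygons in $M$ for each low problem is $n(x_0;x_1,\dots,x_d)$.*

*Proof.* Take a sequence $u_\nu$ of such polygons. After passing to a subsequence, their domains converge to a stable tree, with the usual conventions for strips and continuation discs. We extract a pruned tree, starting from the output.

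Suppose we have reached an intersection point $x\in Y^\circ$ along an end or a long neck. Follow the neck to the first exit of $u_\nu$ from a small ball around $x$.

* If this exit is at unbounded distance from the next thick part, translate to it. Lemma 7.2 gives a nonconstant strip with output $x$.
* Otherwise, if there is a next thick part, the maps stay near $x$ on one of its ends. Lemma 7.2 gives a polygon on that part with output $x$.
* If an input end is reached without a further exit, $x$ is the original input.

Finite energy implies that each extracted component converges at its punctures to intersection points of the $L_i^Y$. Stop at those on $D$, and continue at those in $Y^\circ$. Nonconstant strips strictly change the action, so the process terminates. By Lemma 5.2, the resulting tree is a single rigid polygon $v$ with the original corners.

Suppose $v$ meets $D$. It does so transversely at an interior point $z$, and $v(z)$ is one of the points used to define the sets $V$. On a small circle around $z$, the maps $u_\nu$ converge smoothly to $v$. They map this circle to a noncontractible loop in $V$ on which $|F_\nu|<\epsilon/4$.

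By Stokes' theorem, the area of $u_\nu$ inside the circle converges to the integral of $v^*\lambda$ around it. This integral tends to zero with the radius, because $\lambda$ vanishes on the characteristic circles. That contradicts Lemma 7.1.

So $v$ lies in $Y^\circ$. The convergence is smooth, and there is no breaking at the ends. Conversely, every rigid $J$-polygon in $Y^\circ$ is regular and lies in $K_\nu$ for large $\nu$. The implicit function theorem gives an orientation-preserving bijection between the two sets of polygons. ∎

## 8. Proof of Theorem 1.1

Use Lemma 3.4 to choose admissible branes in $M$ representing the countably many isotopy classes of equivariant branes. Add generators from Proposition 3.3(3), and apply Proposition 4.1. Let $\mathcal O^M$ and $\mathcal O^X$ be the resulting ordinary and equivariant directed categories.

Fix $N$. By (F1), on the first $N$ objects we may use the data of §§6–7. All generators of $\mathcal O^M$ of reduced degree at most one lie in $Y^\circ$. Propositions 6.3 and 7.3 show that
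$$x\longmapsto1_x$$
defines a strict $A_\infty$-functor $\tau\mathcal O^M\to\tau\mathcal O^X$ on these objects, and that it matches continuation cocycles.

We check that it is a quasi-isomorphism. For a pair $i>j$, quotient both Floer complexes by their terms of reduced degree greater than one. The map $x\mapsto1_x$ is an injective chain map between these quotients. Only free orbits contribute to its target.

Filter the cokernel by action. Its graded pieces are shifted reduced Morse complexes of the spaces $O_T$, cut off above reduced degree one. For a free orbit, $O_T\cong E$ is contractible. The cokernel is therefore acyclic in reduced degrees at most zero. So our map is an isomorphism on cohomology in those degrees, as required.

Lemma 2.1 now gives a quasi-equivalence between the localizations. One of them is $\mathcal W_T(X)_{-\mathbf 1}$. The other is a full subcategory of $\mathcal W(M)$ containing generators. Finally, $M$ is the Stein completion of $Y\setminus D$, by Proposition 3.3(4). ∎
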